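# Brauer groups and irrationality of moduli spaces of principal bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any complex semisimple group. We give closed formulas for the Brauer groups of the moduli stack of $G$-bundles on a curve and of the smooth locus of the moduli space. We then compute the Brauer group of a desingularization of every component of the moduli space. It vanishes for simply connected, almost simple and adjoint groups, but in general it can be any finite abelian group. In particular, on every curve of genus at least two there are semisimple groups whose moduli spaces of bundles are unirational but not stably rational.

## 1. Introduction

Let $C$ be a smooth connected complex projective curve of genus $g$. Let $G$ be a connected semisimple group and let $\delta\in\pi:=\pi_1(G)$. Write $\mathcal M$ for the stack of $G$-bundles on $C$ of topological type $\delta$. For $g\ge2$, write $M=M_G^\delta$ for the moduli space of semistable bundles of type $\delta$. Let $M^{\rm rs}$ be its regularly stable locus, which is the smooth locus if $g\ge3$.

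We put $\operatorname{Br}=H^2_{\text{ét}}(-,\mathbb G_m)_{\rm tors}$. The *unramified Brauer group* $\operatorname{Br}_{\rm nr}(M)$ is the Brauer group of any smooth projective model of $M$. It is a stable birational invariant, so it vanishes if $M$ is stably rational.

### Previous results

Biswas and Holla [BH], extending [BBGN] and [BHg], treated $g\ge3$. For simply connected $G$ they proved that $\operatorname{Br}(\mathcal M)=0$ and that $\operatorname{Br}(M^{\rm rs})$ is dual to the centre. For general $G$ they placed both groups in exact sequences, which they analysed case by case for the classical groups. Parahoric and parabolic versions are in [P] and [BC].

The group $\operatorname{Br}_{\rm nr}$ is known to vanish for vector bundles with fixed determinant, by Nitsure [Ni] in rank two and Biswas–Hogadi–Holla [BHH1] in general. It also vanishes for $\mathrm{PGL}_n$ [BHH2], and there is a quiver analogue [BPT]. Rationality is known for fixed determinant of degree coprime to the rank [KS], and in some twisted symplectic cases [BHf2]. To my knowledge, $\operatorname{Br}_{\rm nr}(M)$ has not been computed for general $G$, and no $M_G^\delta$ with $G$ semisimple was known to be irrational.

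### Notation

For an abelian group $A$, put $A^*=\operatorname{Hom}(A,\mathbb Q/\mathbb Z)$. Write the universal cover as $\widetilde G=G_1\times\dots\times G_s$ with $G_i$ almost simple. Its centre is $Z=P/Q\supset\pi$, where $P$ and $Q$ are the coweight and coroot lattices.

Let $b_i$ be the Weyl-invariant form of the $i$-th factor, normalized so that short coroots have square $2$, and extended by zero on the other factors. Since $b_i(P,Q)\subset\mathbb Z$, it induces a symmetric pairing $b_i:Z\times Z\to\mathbb Q/\mathbb Z$.

Put $H=H^1(C,\mathbb Z)$, $\Gamma=H\otimes\pi$ and $\operatorname{Alt}(\Gamma)=(\Lambda^2\Gamma)^*$. Define
$$e_i(u,v)=\int_Cb_i(u\cup v),\qquad r_i=\big(b_i(\delta,\cdot),\,-e_i\big)\in Z^*\oplus\operatorname{Alt}(\Gamma).$$
These pairings are familiar from the Picard group computations in [BLS] and [BHf1].

### New results

**Theorem A.** *For every $g\ge0$,*
$$\operatorname{Br}(\mathcal M)\cong\big(\pi^*\oplus\operatorname{Alt}(\Gamma)\big)/\langle r_1,\dots,r_s\rangle .$$
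*If $g\ge3$, or if $g=2$ and $G$ has no factor of type $A_1$, then*
$$\operatorname{Br}(M^{\rm rs})\cong\big(Z^*\oplus\operatorname{Alt}(\Gamma)\big)/\langle r_1,\dots,r_s\rangle .$$

The case $\pi=0$, $g\ge3$ is [BH, Theorem 1.1]. In general no extension problem or unknown differential remains. For example, for $G=\mathrm{SL}_n/\mu_m$ and $\delta\in\pi\subset\mathbb Z/n$,
$$\operatorname{Br}(M^{\rm rs})\cong(\mathbb Z/m)^{g(2g-1)-1}\oplus(\mathbb Z/n\oplus\mathbb Z/m)/\langle(\delta,n/m)\rangle .$$

Our main theorem determines which classes are unramified. Let $S^2\pi$ be the symmetric square of $\pi$, and regard $b_i$ as a homomorphism $S^2\pi\to\mathbb Q/\mathbb Z$. The *length* of $q\in S^2\pi$ is the least $k$ such that $q=a_1a_1'+\dots+a_ka_k'$ with $a_j,a'_j\in\pi$. Let $m_i$ be the order of $b_i(\delta,\cdot)\in Z^*$, and put
$$I_\delta=\{q\in S^2\pi:\ m_i\,b_i(q)=0\text{ for all }i\}.$$
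Let $I_\delta^{\le k}$ be the subgroup generated by the elements of $I_\delta$ of length at most $k$.

**Theorem B.** *For every $g\ge2$, every semisimple $G$ and every $\delta$,*
$$\operatorname{Br}_{\rm nr}(M_G^\delta)\cong\big(I_\delta/I_\delta^{\le2g}\big)^*.$$

**Theorem C.** *Let $g\ge2$.*

1. *$\operatorname{Br}_{\rm nr}(M_G^\delta)=0$ if $G$ is adjoint, or if $\pi$ can be generated by $4g-3$ elements. The latter case includes all simply connected and all almost simple groups.*
2. *The bound is sharp: there is a group $G$ with $\pi\cong(\mathbb Z/25)^{4g-2}$ and $\operatorname{Br}_{\rm nr}(M_G^0)\cong\mathbb Z/5$.*
3. *For every finite abelian group $A$ and every $g_0\ge2$ there is a semisimple $G$ such that, for all $C$ and all $\delta$, the group $\operatorname{Br}_{\rm nr}(M_G^\delta)$ is isomorphic to $A$ if $g\le g_0$, and is zero if $g>g_0$.*
4. *There is a group $G=\mathrm{SL}_2^{\,s}/(\mathbb Z/2)^{4g}$, with $s=2g(4g+1)-1$, such that $\operatorname{Br}_{\rm nr}(M^0_G)\cong\mathbb Z/2$.*

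Every $M_G^\delta$ is unirational. Indeed, by uniformization [DS], the countably many Bruhat cells of the affine Grassmannian together parametrize all bundles, so one of them dominates $M^\delta_G$. Part 3 therefore gives the following.

**Corollary.** *For every curve of genus at least two there is a semisimple group $G$ such that every component of the moduli space of $G$-bundles is unirational but not stably rational.*

The idea of detecting unramified classes on decomposable bivectors comes from the work of Saltman [Sa] and Bogomolov [Bo] on Noether's problem. Bogomolov's criterion was applied to $\mathrm{PGL}_n$-bundles in [BHH2]. The main new ingredients here are a computation of the second homology of the moduli stack (§2) and a construction of bundles with prescribed obstruction class that works for all root systems (§4).

**Conventions.** We identify $\mathbb Q/\mathbb Z$ with the roots of unity by the exponential. We identify étale and singular cohomology with finite coefficients. For purity, residues and the stable birational invariance of $\operatorname{Br}_{\rm nr}$, see [CS].

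## 2. Proof of Theorem A

### 2.1. Auxiliary stacks

Let $\pi\subset A\subset Z$ be a subgroup and put $G_A=\widetilde G/A$. A family of $G_A$-bundles of type $\delta$ parametrized by $S$ has an obstruction class $o\in H^2(S\times C,A)$ to lifting to $\widetilde G$. We fix signs so that, for a bundle induced from the maximal torus, $o$ is the first Chern class modulo $Q$. The Künneth decomposition reads
$$o=c+a+\delta\,[\mathrm{pt}],\qquad c\in H^2(S,A),\quad a\in H^1(S,H\otimes A).\tag{1}$$

The universal bundle defines a weak homotopy equivalence $\operatorname{Bun}_{G_A}\to\operatorname{Map}(C,BG_A)$ [AB, Te]. Apply $\operatorname{Map}(C,-)$ to the fibration $B\widetilde G\to BG_A\to K(A,2)$. This gives a homotopy fibration
$$\Phi\longrightarrow\operatorname{Bun}^\delta_{G_A}\xrightarrow{(c,a)}K(A,2)\times K(H\otimes A,1).$$

Here $\Phi$ is the space of sections of a fibration over $C$ with $3$-connected fibre $B\widetilde G$. The sections over the $1$-skeleton of $C$ form a $2$-connected space, and restriction to the $1$-skeleton has fibre $\Omega^2B\widetilde G$. So $\Phi$ is connected and simply connected, and there is a surjection
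$$\mathbb Z^s=\pi_4(B\widetilde G)\twoheadrightarrow\pi_2(\Phi)=H_2(\Phi).\tag{2}$$
It sends $\nu$ to the constant family on $S^2\times C$, modified by $\nu$ on the top cell.

In particular, $\pi_1(\operatorname{Bun}^\delta_{G_A})=H\otimes A$. Let $\mathcal Y_A$ be the connected finite étale cover corresponding to the subgroup $\Gamma$. It is a smooth stack, and it sits in a homotopy fibration
$$\Phi\longrightarrow\mathcal Y_A\xrightarrow{(c,a)}B_A:=K(A,2)\times K(\Gamma,1).\tag{3}$$

We have $\mathcal Y_\pi=\mathcal M$. Also, $\mathcal Y_Z$ is the rigidification of $\mathcal M$ along the centre $Z/\pi$ of $G$. To see this, note that a family of adjoint bundles of type $\delta$ lifts to $G$ étale locally on the base, and that the sheaf of isomorphism classes of lifts is a torsor under $H^1(C,Z/\pi)$. So the rigidification is a connected finite étale cover of $\operatorname{Bun}^\delta_{G_Z}$. Since $\mathcal M$ is a gerbe over it, its fundamental group is the image of $\pi_1(\mathcal M)=\Gamma$.

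For $g\ge2$, the regularly stable open substack of $\mathcal M$ is a $Z/\pi$-gerbe over $M^{\rm rs}$ [BHf1, §§2, 6]. Hence $M^{\rm rs}$ is an open substack of $\mathcal Y_Z$. It is nonempty, and under the hypotheses of the second part of Theorem A its complement has codimension at least two.

We recall the dimension count behind this last statement; compare [F, Theorem II.6]. The nonstable locus has codimension at least $(g-1)$ times the least codimension of a proper parabolic subgroup [BHf1, proof of Lemma 2.1]. A stable bundle with a noncentral automorphism reduces to the centralizer $L$ of a noncentral element of finite order. There are finitely many such $L$ up to conjugacy, each reductive of codimension at least two, and $\dim\operatorname{Bun}_L=(g-1)\dim L$. So such bundles have codimension at least $2(g-1)$.

### 2.2. The second homology

Put $D_A=H_2(B_A)=A\oplus\Lambda^2\Gamma$. The classes $r_i$ define a homomorphism
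$$r:D_A\to(\mathbb Q/\mathbb Z)^s,\qquad r_i(z,u\wedge v)=b_i(\delta,z)-e_i(u,v).$$
Let $K_A=\ker r$.

**Proposition 1.** *The group $H_2(\mathcal Y_A)$ is finitely generated, and $(c,a)$ maps its torsion subgroup isomorphically onto $K_A$. Chern classes of algebraic line bundles span $H^2(\mathcal Y_A,\mathbb Q)$.*

*Proof.* Let $p_i\in H^4(BG_A,\mathbb Q)$ correspond to the invariant polynomial $b_i(\lambda,\lambda)/2$. These classes form the standard basis of
$$H^4(B\widetilde G,\mathbb Z)=\operatorname{Hom}(\pi_4(B\widetilde G),\mathbb Z).$$
Evaluate $p_i$ on the universal bundle and integrate over $C$ to obtain $\theta_i\in H^2(\mathcal Y_A,\mathbb Q)$. By Grothendieck–Riemann–Roch, a nonzero multiple of $\theta_i$ is the Chern class of the determinant of cohomology of the $i$-th summand of the adjoint bundle.

Let $\theta=(\theta_i):H_2(\mathcal Y_A)\to\mathbb Q^s$. By the description of (2), the composite $\pi_4(B\widetilde G)\to H_2(\mathcal Y_A)\to\mathbb Q^s$ is an isomorphism onto $\mathbb Z^s$. Since $\Phi$ is simply connected, the Serre spectral sequence of (3) now gives an exact sequence
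$$0\to\mathbb Z^s\to H_2(\mathcal Y_A)\to D_A\to0 .$$
The group $D_A$ is finite. So the $\theta_i$ form a basis of $H^2(\mathcal Y_A,\mathbb Q)$, and the torsion subgroup of $H_2(\mathcal Y_A)$ is $\ker\theta$. This subgroup maps isomorphically onto the kernel of the induced map $\bar\theta:D_A\to(\mathbb Q/\mathbb Z)^s$.

It remains to show that $\bar\theta=r$ on the generators $(z,u\wedge v)$. Let $S=S^1\times S^1$, with oriented basis $\tau,\sigma$ of $H^1(S,\mathbb Z)$. Lift $z,\delta$ to the cocharacter lattice $\Lambda$ of $G_A$, and lift $u,v$ to $H\otimes\Lambda$. Take the topological torus bundle on $S\times C$ with Chern class
$$\tilde o=\tilde z\,\tau\sigma+\tau\tilde u+\sigma\tilde v+\tilde\delta\,[\mathrm{pt}].$$
The classifying map of the induced family of $G_A$-bundles lifts to $\mathcal Y_A$, because $u,v\in\Gamma$. The image of $[S]$ in $D_A$ is $(z,u\wedge v)$, and
$$\theta_i([S])=\tfrac12\int_{S\times C}b_i(\tilde o\cup\tilde o)=b_i(\tilde\delta,\tilde z)-\int_Cb_i(\tilde u\cup\tilde v).$$
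Modulo $\mathbb Z$, this is $r_i(z,u\wedge v)$. ∎

### 2.3. The Brauer group

Let $X$ be a smooth connected stack with finitely generated $H_1$ and $H_2$, such that Chern classes span $H^2(X,\mathbb Q)$. The Kummer sequence identifies $\operatorname{Br}(X)$ with the quotient of $H^2(X,\mathbb Q/\mathbb Z)=H_2(X)^*$ by $\operatorname{Pic}(X)\otimes\mathbb Q/\mathbb Z$. The latter subgroup is the image of $\operatorname{Hom}(H_2(X),\mathbb Q)$. Therefore
$$\operatorname{Br}(X)=(H_2(X)_{\rm tors})^*.\tag{4}$$

By Proposition 1, $\operatorname{Br}(\mathcal Y_A)=K_A^*=D_A^*/\langle r_1,\dots,r_s\rangle$. Explicitly, using $\operatorname{Alt}(\Gamma)=H^2(\Gamma,\mathbb Q/\mathbb Z)$, the quotient map is
$$\beta:D_A^*\to\operatorname{Br}(\mathcal Y_A),\qquad\beta(\chi,\omega)=\chi(c)+a^*\omega.\tag{5}$$

Taking $A=\pi$ gives the first part of Theorem A. Removing a closed substack of codimension at least two from a smooth stack does not change $H_1$ or $H_2$. So (4), applied to $M^{\rm rs}\subset\mathcal Y_Z$, gives the second part. ∎

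## 3. Detecting ramification

From now on $g\ge2$. Write $\mathcal Y,D,K$ for $\mathcal Y_Z,D_Z,K_Z$.

A *test field* is a field $F=\kappa((t))$, where $\kappa\supset\mathbb C$ is equipped with an isomorphism $\sigma:\operatorname{Gal}(\kappa)\to\widehat{\mathbb Z}$. Let $\tau$ be the Kummer character of $t$. Then $(\tau,\sigma)$ identifies $\operatorname{Gal}(F)$ with $\widehat{\mathbb Z}^2$. Hence $\operatorname{Br}(\kappa)=0$ and $\operatorname{Br}(F)=(\mathbb Q/\mathbb Z)\,\tau\sigma$.

**Lemma 2.** *Let $U$ be a smooth connected complex variety. A class $\alpha\in\operatorname{Br}(U)$ is unramified if and only if it vanishes at every point of $U$ with values in a test field.*

*Proof.* Choose a smooth compactification $\overline U$. A $\kappa((t))$-point of $U$ extends to a $\kappa[[t]]$-point of $\overline U$, and $\operatorname{Br}(\kappa[[t]])=\operatorname{Br}(\kappa)=0$. This proves necessity.

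Suppose $\alpha\notin\operatorname{Br}(\overline U)$. By purity, $\alpha$ has a nonzero residue $\rho:\operatorname{Gal}(k)\to\mathbb Q/\mathbb Z$ along some prime divisor with function field $k$. Completion along this divisor gives a $k((t))$-point of $U$.

Choose $\gamma$ with $\rho(\gamma)\ne0$. In $\operatorname{Gal}(k((x)))=\operatorname{Gal}(k)\times\widehat{\mathbb Z}$, the element $(\gamma,1)$ generates a closed subgroup isomorphic to $\widehat{\mathbb Z}$. Let $\kappa$ be its fixed field. The pullback of $\alpha$ to $\kappa((t))$ has residue $\rho|_{\operatorname{Gal}(\kappa)}\neq0$, so it is nonzero. ∎

Let $F$ be a test field and $\xi\in\mathcal Y(F)$. The classes in (1) pull back to
$$\xi^*c=z\,\tau\sigma,\qquad\xi^*a=\tau u+\sigma v,$$
with $z\in Z$ and $u,v\in\Gamma$. Put $[\xi]=(z,u\wedge v)\in D$. By (5),
$$\xi^*\beta(\chi,\omega)=\big(\chi(z)+\omega(u\wedge v)\big)\,\tau\sigma.\tag{6}$$
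Since $\beta(r_i)=0$ for all $i$, it follows that $[\xi]\in K$.

Call an element of $K$ *decomposable* if it has the form $(z,u\wedge v)$. We have shown that each $[\xi]$ is decomposable. The next section proves the converse.

## 4. Bundles with prescribed obstruction class

A field is *pseudo-algebraically closed* (PAC) if every geometrically integral variety over it has a rational point. We use two facts.

* For every projective profinite group, every field has a PAC extension with that absolute Galois group (Lubotzky–van den Dries, [FJ, §23.1]).
* Algebraic extensions of PAC fields are PAC (Ax–Roquette, [FJ, §11.2]).

Fix a PAC field $\kappa\supset\mathbb C$ with absolute Galois group $\widehat{\mathbb Z}$, and put $F=\kappa((t))$.

**Proposition 3.** *Every decomposable element of $K$ equals $[\xi]$ for some $\xi\in\mathcal Y(F)$.*

*Proof.* Let $(z,u\wedge v)\in K$. It suffices to construct a $\widetilde G/Z$-bundle on $C_F$ with obstruction class
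$$\tau\cup\varphi+\eta,\tag{7}$$
where
$$\varphi=z\sigma+u\in H^1(C_\kappa,Z),\qquad\eta=\sigma v+\delta[\mathrm{pt}]\in H^2(C_\kappa,Z).$$
Such a bundle lifts to an $F$-point of $\mathcal Y$, because $u,v\in\Gamma$.

This problem can be solved one simple factor at a time. For the rest of the proof, therefore, $G$ is simple and adjoint, with form $b$, Coxeter number $h$ and maximal torus $T$. Let $\widetilde T$ be the preimage of $T$ in $\widetilde G$.

Put $N=S^1\times C$. The curve $C_\kappa$ is an étale $K(\pi,1)$. Its fundamental group is the profinite completion of $\pi_1(N)=\mathbb Z\times\pi_1(C)$, which is a good group in Serre's sense. Thus $C_\kappa$ and $N$ have the same cohomology with finite local coefficients. Under this identification, the hypothesis $r(z,u\wedge v)=0$ says that
$$\int_Nb(\varphi\cup\eta)=0.\tag{8}$$

**Step 1: a copy of $Z$ in the normalizer of $T$.** Let $\alpha_1,\dots,\alpha_l$ be the simple roots and $\alpha_0$ the lowest root. Let $\Omega$ be the subgroup of the Weyl group that permutes $\alpha_0,\dots,\alpha_l$, and write $w\alpha_j=\alpha_{w(j)}$. Denote the fundamental weights and coweights by $\varpi_j$ and $\varpi_j^\vee$, with $\varpi_0=0$ and $\varpi_0^\vee=0$.

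Put $y=\frac1h\sum_j\varpi_j^\vee$. Then $\alpha_j(y)=1/h$ for $j\ge1$, and $\alpha_0(y)=1/h-1$. It follows that
$$y-wy=\varpi^\vee_{w(0)}\qquad(w\in\Omega).\tag{9}$$
The map $w\mapsto\varpi^\vee_{w(0)}\bmod Q$ is an isomorphism $\Omega\to Z$ [Bou, VI, §2.3]. We use it to identify these two groups. By (9), $\Omega$ fixes $\varepsilon=\exp(2\pi iy)\in T$.

Choose nonzero root vectors $E_j$ for the $\alpha_j$, and put $E=\sum_{j=0}^lE_j$. By Kostant [Ko, §6], $E$ is regular semisimple. We claim that each $w\in\Omega$ has a unique representative in $N_G(T)$ that fixes $E$.

The characters $(x,\lambda)\mapsto\alpha_j(x)/\lambda$ of $T\times\mathbb G_m$, for $0\le j\le l$, are linearly independent. So some representative of $w$ multiplies $E$ by a scalar $\lambda$. Since $E$ is not nilpotent, some basic invariant polynomial $f$ satisfies $f(E)\ne0$. We have $\operatorname{Ad}(\varepsilon)E=e^{2\pi i/h}E$ and $\deg f\le h$, so $\deg f=h$. Hence $\lambda^h=1$, and multiplying the representative by a power of $\varepsilon$ makes $\lambda=1$. Uniqueness holds because the stabilizer of $E$ in the adjoint torus $T$ is trivial.

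This embeds $\Omega$ in $N_G(T)$ as a subgroup. Its preimage $\widetilde\Omega\subset\widetilde G$ is abelian, because it lies in the centralizer of $E$, which is a torus.

**Step 2: reduction to a twisted torus.** The abelianization of $\pi_1^{\text{ét}}(C_\kappa)$ is $\widehat{\mathbb Z}^{2g+1}$. So $\varphi:\pi_1^{\text{ét}}(C_\kappa)\to\Omega$ lifts to $\widetilde\Omega$. Twisting by $\varphi$ gives an exact sequence of group schemes over $C_\kappa$,
$$1\to Z\to\widetilde T_\varphi\to T_\varphi\to1.$$
Let $\partial$ denote its connecting map from $H^1$ to $H^2$.

A $T_\varphi$-torsor $L$ induces a torsor under the inner twist $G_\varphi$, and hence a $G$-bundle. The twisting cocycle lifts to $\widetilde G$, so this $G$-bundle has obstruction class $\partial L$. Since $\partial$ is a homomorphism, it suffices to show that both terms of (7) lie in $\partial H^1(C_F,T_\varphi)$.

For the first term, consider the cocycle $\gamma\mapsto\varepsilon^{\tau(\gamma)}$. Lift it to the cochain $\gamma\mapsto\tau(\gamma)y$ with values in $\widetilde T_{\rm tors}=(Q\otimes\mathbb Q)/Q$. Write $w_\gamma\in\Omega$ for $\varphi(\gamma)$. By (9), the coboundary of this cochain is
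$$(\gamma,\gamma')\longmapsto\tau(\gamma')(w_\gamma y-y)=-\varphi(\gamma)\tau(\gamma').$$
Thus $\tau\cup\varphi$ lies in the image of $\partial$.

**Step 3: $\eta$ lifts to $H^2(N,P_\varphi)$.** Here $P_\varphi$ and $Q_\varphi$ are the local systems of lattices on $N$ defined by $\varphi$. Let $J$ be the image of $H^2(N,P_\varphi)$ in the finite group $H^2(N,Z)$. By Poincaré duality, the annihilator of $J$ in $H^1(N,Z^*)$ is
$$\ker\big(H^1(N,Z^*)\to H^1(N,P_\varphi^*)\big)=\operatorname{im}\big(H^0(N,Q^*_\varphi)\to H^1(N,Z^*)\big).$$
By (8), it suffices to show that this group consists of multiples of $b(\varphi,\cdot)$.

Let $x\in Q^*$ be invariant under the image of $\varphi$. Choose rational lifts $x_j$ of $x(\alpha_j^\vee)$, for $0\le j\le l$, that are constant on the orbits of that image. Define a linear form $\tilde x$ on $Q\otimes\mathbb Q$ by $\tilde x(\alpha_j^\vee)=x_j$ for $j\ge1$. It lifts $x$, so $\tilde x(\alpha_0^\vee)=x_0-k$ for some integer $k$.

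For $w$ in the image of $\varphi$, evaluation on the simple coroots gives
$$w\tilde x-\tilde x=-k\,\varpi_{w(0)}=-k\,b(\varpi_{w(0)}^\vee,\cdot).$$
The last equality holds because $\alpha_{w(0)}$ is a long root. So the connecting map sends $x$ to $-k\,b(\varphi,\cdot)$, as required.

**Step 4: $\eta$ lies in the image of $\partial$.** Let $C'\to C_\kappa$ be the $\Omega$-torsor defined by $\varphi$. It has degree $n=|Z|$.

We have $\operatorname{Br}(C')=0$. Indeed, let $\kappa'$ be the field of constants of a component of $C'$. By Tsen's theorem and the Hochschild–Serre sequence, it suffices that $\operatorname{Br}(\kappa')$ and $H^1(\kappa',\operatorname{Pic})$ vanish. The first vanishes because $\operatorname{Gal}(\kappa')\cong\widehat{\mathbb Z}$. The second vanishes because $H^1(\kappa',\mathbb Z)=0$ and, $\kappa'$ being PAC, every torsor under the Jacobian is trivial.

The torus $\widetilde T_\varphi$ splits on $C'$. By restriction and corestriction, $n$ therefore kills $H^2(C_\kappa,\widetilde T_\varphi)$.

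The equivariant map $P\to Z\subset\widetilde T$ factors as
$$P\xrightarrow{\ 1/n\ }(\tfrac1nP)/Q\subset\widetilde T\xrightarrow{\ n\ }\widetilde T .$$
By Step 3, and by comparison of cohomology for the finite module $(\frac1nP)/Q$, the image of $\eta$ in $H^2(C_\kappa,\widetilde T_\varphi)$ is divisible by $n$. Hence it is zero. So $\eta\in\partial H^1(C_\kappa,T_\varphi)$, and pulling back to $C_F$ completes the proof. ∎

## 5. Proof of Theorem B

Let $K_{\rm dec}\subset K$ be the subgroup generated by the decomposable elements.

**Proposition 4.** *$\operatorname{Br}_{\rm nr}(M)$ is the subgroup $(K/K_{\rm dec})^*$ of $\operatorname{Br}(\mathcal Y)=K^*$.*

*Proof.* We replace $\mathcal Y$ by a variety. For each of the finitely many decomposable elements, choose a point given by Proposition 3. Choose a quasi-compact open substack $\mathcal Y_0\subset\mathcal Y$ that contains these points and has complement of codimension at least two. A sufficiently large Harder–Narasimhan truncation will do.

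The adjoint bundle defines an affine morphism of finite type from $\mathcal Y$ to the stack of vector bundles. The usual Quot scheme presentation therefore gives $\mathcal Y_0=[R/\mathrm{GL}_m]$, with $R$ smooth and quasi-projective.

Let $W$ be the space of $m\times(m+1)$ matrices of rank $m$, and put $U=(R\times W)/\mathrm{GL}_m$. This is a Zariski locally trivial bundle over $\mathbb P^m$ with fibre $R$, so it is a smooth variety. It is also open in a vector bundle over $\mathcal Y_0$, with complement of codimension two in each fibre. Consequently:

* $\operatorname{Br}(U)=\operatorname{Br}(\mathcal Y)=K^*$, by (4);
* every field-valued point of $\mathcal Y_0$ lifts to $U$;
* $U$ is stably birational to $M$, because $M^{\rm rs}$ is open and dense in $\mathcal Y$.

By §3 and Proposition 3, the elements $[\xi]$ coming from test field points of $U$ are exactly the decomposable elements of $K$. Lemma 2 and (6) now give the result. ∎

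It remains to identify $K/K_{\rm dec}$. Define
$$\mu:\Lambda^2\Gamma\to S^2\pi,\qquad(x\otimes a)\wedge(x'\otimes a')\mapsto(x\cdot x')\,aa'.$$
Then $e_i=b_i\circ\mu$. Choose a symplectic basis $x_j,x_j'$ of $H$. In the corresponding coordinates,
$$\mu(u\wedge v)=\sum_{j=1}^g(u_jv_j'-u_j'v_j).$$
So $\mu$ is onto, and the elements $\mu(u\wedge v)$ are exactly the elements of length at most $2g$.

We claim that $\ker\mu$ is generated by the bivectors $(x\otimes a)\wedge(x'\otimes a')$ with $x\cdot x'=0$. (For cyclic $\pi$, a similar calculation appears in [BHH2].) Modulo these bivectors, $\Lambda^2\Gamma$ is generated by the symbols
$$[j;a,a']=(x_j\otimes a)\wedge(x_j'\otimes a').$$
The relation $(x_j+x_k)\cdot(x_j'-x_k')=0$ shows that the symbol does not depend on $j$. The relation $(x_1+x_1')\cdot(x_1+x_1')=0$ shows that it is symmetric in $a,a'$. Thus $aa'\mapsto[1;a,a']$ is inverse to $\mu$ on the quotient, which proves the claim.

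Now consider the map $K\to S^2\pi$ given by $(z,w)\mapsto\mu(w)$. The value $b_i(\delta,z)$ depends only on the $i$-th component of $z$, and it ranges over $\frac1{m_i}\mathbb Z/\mathbb Z$. So the image of $K$ is $I_\delta$, and the image of $K_{\rm dec}$ is $I_\delta^{\le2g}$. The kernel is
$$\{z\in Z:\ b_i(\delta,z)=0\text{ for all }i\}\oplus\ker\mu,$$
which lies in $K_{\rm dec}$ by the claim. Hence $K/K_{\rm dec}\cong I_\delta/I_\delta^{\le2g}$, and Theorem B follows. ∎

## 6. Proof of Theorem C

### 6.1. Products and vanishing

The group $I_\delta/I_\delta^{\le2g}$ is additive for products $G'\times G''$. Indeed,
$$S^2\pi=S^2\pi'\oplus S^2\pi''\oplus(\pi'\otimes\pi'').$$
The last summand is generated by products that every $b_i$ kills, and the projections to the first two summands do not increase length.

**Proof of part 1.** Suppose $\pi$ has $4g-3$ generators. We show that every $q\in S^2\pi$ has length at most $2g$. Products of elements of coprime orders vanish, so the length of $q$ is the maximum of the lengths of its primary parts. We may thus assume that $\pi$ is a $p$-group.

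Lift $q$ to a quadratic form in $4g-3$ variables over $\mathbb Z_p$. Every form in at least five variables over $\mathbb Q_p$ is isotropic. By Witt decomposition, the lift therefore vanishes on a subspace of dimension $2g-3$. The intersection of this subspace with $\mathbb Z_p^{4g-3}$ is a direct summand, cut out by $2g$ coordinates in a suitable basis. The lift lies in the ideal of these coordinates, so it is a sum of $2g$ products.

For almost simple $G$, the group $\pi$ needs at most two generators. The adjoint case follows by additivity. ∎

### 6.2. Groups attached to quadrics

Let $n$ be a power of a prime $p$. Let $V$ be a free $\mathbb Z/n$-module of finite rank, and let $\Sigma\subset V$ be a spanning set. Evaluation embeds $\pi:=\operatorname{Hom}(V,\mathbb Z/n)$ in $(\mathbb Z/n)^\Sigma$, the centre of $\mathrm{SL}_n^\Sigma$. Put
$$G_\Sigma=\mathrm{SL}_n^\Sigma/\pi.$$
Then $S^2\pi$ is the module of quadratic forms on $V$. For $\mathrm{SL}_n$ we have $b(a,a')=-aa'/n$. Hence
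$$I_\delta=\{f\in S^2\pi:\ f(x)\in\delta(x)\cdot\mathbb Z/n\ \text{ for all }x\in\Sigma\}.\tag{10}$$

By Smith normal form, the common kernel of $k$ linear forms on $V$ contains a free direct summand of rank $\operatorname{rank}V-k$. Therefore:

$(\ast)$ *A form of length at most $k$ vanishes on a free direct summand of rank $\operatorname{rank}V-k$.*

Write $\mathbb H$ for the hyperbolic plane. If a form $q$ has an orthogonal summand $\mathbb H$ with hyperbolic basis $v,v'$, then its zero set $\Sigma(q)$ spans $V$. Indeed, it contains $v$, $v'$ and $v-q(z)v'+z$ for every $z\perp\mathbb H$.

**Lemma 5.** *Suppose that $q$ has an orthogonal summand $\mathbb H^2$, or that $p\ge5$ and $q$ has an orthogonal summand $\mathbb H$. Let $d\mid n$. If a quadratic form $f$ vanishes modulo $d$ on $\Sigma(q)$, then $f$ is a multiple of $q$ modulo $d$.*

*Proof.* All values of $f$ are taken modulo $d$.

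In the first case, let $v_1,v_1',v_2,v_2'$ be a hyperbolic basis of $\mathbb H^2$, and let $B$ be the polar form of $f$. Subtract a multiple of $q$ so that $B(v_1,v_1')=0$. The following are zeros of $q$: the four basis vectors, the sums of two basis vectors from different planes, and $v_1+v_1'+v_2-v_2'$. Evaluating $f$ on them shows that $f$ vanishes on $\mathbb H^2$.

Let $z\perp\mathbb H^2$ and put $x=v_1-q(z)v_1'+z$. Then $x$, $x+v_2$ and $x+v_2'$ are zeros of $q$, so $B(v_2,z)=B(v_2',z)=0$. By symmetry, $B(v_1,z)=B(v_1',z)=0$. Finally $f(z)=f(x)=0$. So $f=0$.

In the second case, write $q=xy+q'(z)$. After subtracting a multiple of $q$, we have $f=x\ell(z)+y\ell'(z)+f'(z)$ with $\ell,\ell'$ linear. Evaluating at $(t,-q'(z)/t,z)$ gives
$$\ell(z)t^2+f'(z)t-q'(z)\ell'(z)=0\qquad(t=1,2,3).$$
The Vandermonde determinant is a unit, so $\ell=0$ and $f'=0$. By symmetry, $\ell'=0$. ∎

**Proof of part 2.** Take $n=25$ and $\nu=x^2-2y^2$, which is anisotropic modulo $5$. Put
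$$q=\mathbb H^{2g-3}\perp\nu\perp5\nu,\qquad G=G_{\Sigma(q)}.$$
The rank of $V$ is $4g-2$. By (10) and Lemma 5, $I_0=\langle q\rangle\cong\mathbb Z/25$. The form $5q$ has length at most $2g-1$.

Suppose a unit multiple of $q$ has length at most $2g$. By $(\ast)$, $q$ vanishes on a free summand $V_0$ of rank $2g-2$. Modulo $5$, the form $\mathbb H^{2g-3}\perp\nu$ has Witt index $2g-3$. So the projection of $V_0/5V_0$ to this block has a nonzero kernel. Thus $V_0$ contains a vector $(5w',w'')$ whose component $w''$ in the last block is nonzero modulo $5$. At this vector $q$ takes the value $5\nu(w'')\ne0$, a contradiction.

Hence $I_0^{\le2g}=\langle5q\rangle$, and the quotient is $\mathbb Z/5$. ∎

**Proof of part 3.** By additivity, we may assume $A=\mathbb Z/n$ with $n$ a power of $p$. Put
$$m=2g_0+2,\qquad q=\mathbb H^m,\qquad G=G_{\Sigma(q)}.$$
We first show that, for every $\delta$,
$$I_\delta=\langle q\rangle+\delta\pi.\tag{11}$$
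The inclusion $\supset$ follows from (10).

For the converse, write $\delta=d\delta'$, where $d\mid n$ and $\delta'$ is part of a basis of $\pi$. Put $V'=\ker\delta'$. Then $q|_{V'}$ has an orthogonal summand $\mathbb H^{m-2}$. To see this, start with a hyperbolic basis $v_j,v_j'$. Change the basis $v_1,\dots,v_m$ so that $\delta'(v_j)=0$ for $j\ge2$. Then change $v_2',\dots,v_m'$ so that $\delta'(v_j')=0$ for $j\ge3$. Each time, make the dual change on the other half of the basis.

Let $f\in I_\delta$. It vanishes on the zeros of $q$ in $V'$. By Lemma 5 applied to $V'$, we have $f=cq+\delta'\ell$ for some $c\in\mathbb Z/n$ and $\ell\in\pi$.

The form $\delta'\ell$ vanishes modulo $d$ on $\Sigma(q)$. Lemma 5 gives $\delta'\ell\equiv c'q\pmod d$. Evaluating at a vector of $V'$ with $q=1$ gives $c'\equiv0$. Since $\delta'$ is a coordinate, it follows that $\ell\equiv0\pmod d$. This proves (11).

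If $c\neq0$, then $cq$ has length at least $m$. Otherwise $(\ast)$ would give a totally isotropic subspace of dimension greater than $m$ for the nondegenerate form $q\bmod p$ of rank $2m$. In particular, $I_\delta/\delta\pi\cong\mathbb Z/n$.

If $g\le g_0$ and $c\ne0$, then every element $cq+\delta\ell$ has length at least $m-1>2g$. So $I_\delta^{\le2g}=\delta\pi$, and the quotient is $\mathbb Z/n$. If $g>g_0$, then $q$ has length $m\le2g$, and the quotient is zero. ∎

**Proof of part 4.** Take $n=2$ and $q=\mathbb H^{2g-1}\perp(x^2+xy+y^2)$. The space $S^2\pi$ has dimension $2g(4g+1)=s+1$. By Lemma 5, we can choose a set $\Sigma$ of $s$ zeros of $q$ such that $0$ and $q$ are the only quadratic forms vanishing on $\Sigma$. This set spans $V$, since otherwise the square of a nonzero linear form would vanish on it.

For $G=G_\Sigma$ we then have $I_0=\{0,q\}$. The form $q$ has rank $4g$ and Witt index $2g-1$, so by $(\ast)$ its length exceeds $2g$. Hence $\operatorname{Br}_{\rm nr}(M_G^0)\cong\mathbb Z/2$. ∎
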